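\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\begin{document}
\title[The Ten Martini Problem for complex coupling]{On the Ten Martini Problem for almost Mathieu operators with complex coupling constants}
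\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47B36, 47A10; Secondary 37C55, 47B28.}
\keywords{Almost Mathieu operator, non-self-adjoint Jacobi operator, Cantor spectrum.}

\begin{abstract}
We prove that the spectrum of the almost Mathieu operator $H=S^++S^-+2\la\cos(2\pi(\theta+\cdot\,\al))$ in $\ell^2(\bbZ)$ is a Cantor subset of the complex plane for every complex coupling constant $\la$ with $|\la|\neq0,1$ and every Diophantine frequency $\al$. The same conclusion holds for Baire generic $\al$.

In particular, none of the spectral arcs familiar from complex periodic and algebro-geometric Jacobi operators survives. The proof rests on an exact formula for the eigenfunctions of the dual operator, which determines the direction in the complex plane in which a gap opens.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The Ten Martini Problem of Kac and Simon concerns the almost Mathieu operator
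\begin{equation}\label{1.1}
H=S^++S^-+b,\qquad b(n)=2\la\cos(2\pi(\theta+n\al)),\quad n\in\bbZ,
\end{equation}
in $\ell^2(\bbZ)$, where $(S^\pm f)(n)=f(n\pm1)$, $\theta$ is real, and $\al$ is irrational. It asks for a proof that the spectrum $\sigma(H)$ is a Cantor set. For {\it real} $\la\ne0$ this was achieved by Avila and Jitomirskaya \cite{AJ09}, after work of Bellissard and Simon \cite{BS82}, Choi, Elliott, and Yui \cite{CEY90}, and many others, and after Puig \cite{Pu04} had settled Diophantine $\al$ and $\la\neq0,\pm1$. Recent extensions to other real potentials are due to Ge, Jitomirskaya, and You \cite{GJY26a}, \cite{GJY26b} and to Han, Schlag, and Yang \cite{HSY26}.

For {\it complex-valued} coefficients, the best understood spectra consist of curves. Na{\u\i}man \cite{Na62} showed that periodic Jacobi operators have spectral arcs. Batchenko and Gesztesy \cite{BG05} proved that quasi-periodic algebro-geometric coefficients produce finitely many analytic arcs, which may cross. For the potential $\la e^{2\pi in\al}$ the spectrum is an interval or an ellipse (Sarnak \cite{Sa82}, Boca \cite{Bo00}); see \cite{WYZ22} and \cite{WYZ23} for generalizations. The operator \eqref{1.1} with real $\la$ and complex $\theta$ can be analyzed in terms of the self-adjoint one (cf.\ \cite{LZC21}, \cite{WWYZ23}).

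No such reduction is available for nonreal $\la$. Here Becker and Oltman \cite{BO26} (for $|\la|=1$) and Klopp and Oltman \cite{KO26} recently studied the frequencies $\al=1/N$ and again found eigenvalues on or near curves. The nature of the spectrum at irrational frequencies is listed as an open direction in \cite{BO26}. We know of no nonreal $\la$ for which Cantor spectrum had been established. This paper establishes it for all nonreal $\la$ off the unit circle, at almost every frequency.

A few definitions are needed to state the result. Write $\bbT=\bbR/\bbZ$ and $\|x\|=\dist(x,\bbZ)$. The number $\al$ is {\it Diophantine} if for some $c>0$ and $\tau\geq1$,
\begin{equation}\label{1.2}
\|n\al\|\geq c|n|^{-\tau},\quad n\in\bbZ\backslash\{0\}.
\end{equation}
A {\it Cantor set} is a nonempty compact totally disconnected subset of $\bbC$ without isolated points. A {\it continuum} is a compact connected set with more than one point. We put $v(x)=2\cos(2\pi x)$ and introduce the transfer matrix and the Lyapunov exponent,
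\begin{align}
A_E(\theta)&=\begin{pmatrix}E-\la v(\theta)&-1\\1&0\end{pmatrix},\label{1.3}\\
L(E)&=\lim_{n\to\infty}\frac1n\int_\bbT\ln\|A_E(\theta+(n-1)\al)\cdots A_E(\theta)\|\,d\theta.\label{1.4}
\end{align}
The set $\sigma(H)$ does not depend on $\theta$, and we denote it by $\Sigma_\la$.

The following theorem is proved in Section \ref{s5}.

\begin{theorem}\label{t1.1}
Assume that $\al$ is Diophantine and that $\la\in\bbC$, $|\la|\neq0,1$.

$(i)$ The spectrum $\Sigma_\la$ is a Cantor set. In particular, it contains no arc, and the resolvent set of $H$ is dense and path-connected.

$(ii)$ More generally, let
\[
b(n)=c_+e^{2\pi i(\theta+n\al)}+c_-e^{-2\pi i(\theta+n\al)},\quad c_+c_-=\la^2,\quad M=\max\{|c_+|,|c_-|\}.
\]
If $M\leq1$ or $|c_+|=|c_-|$, then the spectrum of $S^++S^-+b$ is the Cantor set $\Sigma_\la$. Otherwise it equals $\{E\in\bbC\,|\,L(E)=\ln M\}$ and consists of finitely many analytic arcs.

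$(iii)$ Assertions $(i)$ and $(ii)$ hold, simultaneously for all $\la$ with $|\la|\neq0,1$, on a $G_\delta$ set of frequencies containing all Diophantine numbers. Thus the exceptional frequencies, if any, form a meager set of Hausdorff dimension zero.
\end{theorem}

The substance of the theorem is $(i)$; items $(ii)$ and $(iii)$ follow from it by known arguments. We do not settle the case of nonreal $\la$ with $|\la|=1$, nor that of the remaining Liouville frequencies.

The self-adjoint proofs use the rotation number, Kotani theory, and the fact that a nowhere dense subset of $\bbR$ is totally disconnected. These tools are lost for nonreal $\la$. There is also a new phenomenon: an open gap need not disconnect the spectrum. For $\al=1/2$ and $\theta=0$ one has $\sigma(H)=\{E\,|\,E^2-4\la^2\in[0,4]\}$, which is a cross when $\la$ is small and purely imaginary. Similarly, near a resonance of high order the spectrum is modeled on
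\begin{equation}\label{1.5}
\{z\in\bbC\,|\,z^2-h^2\in[0,\infty)\},
\end{equation}
where $h$ is exponentially small. This set is disconnected only if $\Re(h)\neq0$. So it is not enough to prove $h\neq0$, as in Puig's argument. One has to find the argument of $h$.

We do this by means of an exact formula for eigenfunctions (Theorem \ref{t3.1}). It shows that for a resonance of order $k$, the number $h$ is asymptotically a real multiple of $\la^kT_-/T_+$, where $T_\pm$ are explicit series. We also prove that a nontrivial component of the spectrum carries a set of Floquet exponents of positive measure (Theorem \ref{t2.5}). Such a component passes through many resonances, and these must be asymptotically crosses. This yields an identity for $T_-/T_+$, which we continue analytically through the resolvent set to $E=\infty$, where it fails.

Section \ref{s2} treats the dual operator and its phases along a component of the spectrum. Section \ref{s3} derives the exact formula. Section \ref{s4} develops the perturbation theory behind \eqref{1.5}, and Section \ref{s5} contains the continuation argument and the proof of Theorem \ref{t1.1}. Appendix \ref{sA} states the known results on cocycles, products of sines, and boundary values that we use.

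\section{The Lyapunov Exponent, Aubry Duality, and the Phases of a Spectral Continuum}\label{s2}

In this section we pass to the dual operator
\begin{equation}\label{2.1}
J(x)=\la(S^++S^-)+v(x+\cdot\,\al)
\end{equation}
and study the phases $x$ for which $J(x)u=Eu$ has a bounded solution. We start with a known consequence of Avila's global theory (cf.\ the appendix of \cite{Av15}). Let $L(E,y)$, $y\in\bbR$, be defined by \eqref{1.4} with $\theta+iy$ in place of $\theta$.

\begin{lemma}\label{l2.1}
Let $\al$ be irrational, $\la\in\bbC\backslash\{0\}$, and $\ell=\max\{0,\ln|\la|\}$. Then
\begin{align}
&L(E,y)=\max\{L(E),\ln|\la|+2\pi|y|\},\label{2.2}\\
&\Sigma_\la=\{E\in\bbC\,|\,L(E)=\ell\}=\la\Sigma_{1/\la}=\sigma(J(x)),\quad x\in\bbT.\label{2.3}
\end{align}
Moreover, $\Omega=\bbC\backslash\Sigma_\la$ is connected, $L-\ell$ is its Green's function with pole at infinity, and $\Sigma_\la$ has no isolated points.
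\end{lemma}
\begin{proof}
The function $L(E,\cdot)$ is even because $v$ is even. By Theorem \ref{tA.1}\,$(ii)$ it is convex with slopes in $2\pi\bbZ$, and it is $\ln|\la|+2\pi|y|+o(1)$ as $|y|\to\infty$. This gives \eqref{2.2} and $L\geq\ell$. The first equality in \eqref{2.3} now follows from Theorem \ref{tA.1}\,$(i)$, $(ii)$. The other two express Aubry duality: $H$ and $J(x)$ represent the same element of the irrational rotation $C^*$-algebra, which is simple.

The function $L$ is harmonic in $\Omega$, upper semicontinuous, and minimal on $\Sigma_\la$. Hence it is continuous. Also, $L(E)=\ln|E|+o(1)$ at infinity. The remaining assertions follow from the maximum principle and the removability of isolated singularities.
\end{proof}

By \eqref{2.3} it suffices to consider $|\la|<1$. The following hypothesis is in force from now until the end of the proof of Theorem \ref{t5.2}.

\begin{hypothesis}\label{h2.2}
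Suppose \eqref{1.2} and $0<|\la|<1$. Set $\Sigma=\Sigma_\la$ and
\[
\ga=-\ln|\la|,\qquad\ve=\ga/200,\qquad\delta_n=e^{-\ga n/4}.
\]
\end{hypothesis}

We call $(E,x,u)$ a {\it triple} if $x\in\bbT$, $J(x)u=Eu$, $u(0)=1$, and $\|u\|_\infty\leq2$. Let $\Theta(E)$ be the set of phases $x$ of triples with energy $E$. By Theorem \ref{tA.1}\,$(i)$, translation, and compactness, $\Theta(E)\neq\emptyset$ if and only if $E\in\Sigma$, and in that case there is a triple with $\|u\|_\infty=1$. The set-valued map $\Theta$ has a closed graph, and $\Theta(E)=-\Theta(E)$.

For $\kappa>0$ we define the closed sets
\begin{equation}\label{2.4}
\cD_\kappa=\{x\in\bbT\,|\,\|4x+l\al\|\geq\kappa e^{-\ve|l|/2}\text{ for all }l\in\bbZ\}.
\end{equation}
Their union has full measure and is invariant under translation by $\al$. If $x\in\cD_\kappa$, then $\|2x+l\al\|\geq(\kappa/2)e^{-\ve|l|}$ for all $l$.

By Lemma \ref{l2.1} for the coupling $1/\la$ and Theorem \ref{tA.1}\,$(iii)$, the $n$-step transfer matrices of $J(x)u=Eu$ are bounded by $e^{\ga n+o(n)}$, uniformly in $E\in\Sigma$ and $x\in\bbT$. Let $P_{[p,q]}(E,x)$ be the determinant of the restriction of $E-J(x)$ to $[p,q]$. It is $\la^{q-p+1}$ times an entry of a transfer matrix, so
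\begin{equation}\label{2.5}
|P_{[p,q]}(E,x)|\leq e^{o(N)},\quad q-p\leq2N,\;E\in\Sigma,\;x\in\bbT.
\end{equation}
If $J(x)u=Eu$ and $p\leq0\leq q$, Cramer's rule gives
\[
P_{[p,q]}u(0)=\la^{1-p}P_{[1,q]}u(p-1)+\la^{q+1}P_{[p,-1]}u(q+1).
\]
Consequently, if $E\in\Sigma$ and $\|u\|_\infty\leq2$,
\begin{equation}\label{2.6}
|P_{[-N,N]}(E,x+j\al)|\,|u(0)|\leq e^{-\ga(N-|j|)+o(N)},\quad|j|\leq N.
\end{equation}

The next lemma is a variant of Jitomirskaya's interpolation argument \cite{Ji99} (see also \cite{AJ10}), which does not require self-adjointness.

\begin{lemma}\label{l2.3}
Let $E\in\Sigma$, $x_s\in\bbT$, $J(x_s)u_s=Eu_s$, and $\|u_s\|_\infty\leq2$ for $s=1,2,3$. Put $d_n=\min\{\|x_s-x_{s'}+l\al\|\,|\,s\neq s',\,|l|\leq4n\}$. Then, uniformly in these data,
\[
d_n^2\min_s|u_s(0)|\leq e^{-\ga n+o(n)}.
\]
\end{lemma}
\begin{proof}
We may assume $d_n>0$. With $z=e^{2\pi ix}$, the function $Q(z)=z^{6n+1}P_{[-3n,3n]}(E,x)$ is a polynomial of degree $12n+2$ with leading coefficient $-1$. Let $z_\iota$ run through the $12n+3$ points $e^{2\pi i(x_s+j\al)}$, $|j|\leq2n$. Lagrange interpolation gives
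\[
-1=\sum_\iota Q(z_\iota)\prod_{\iota'\neq\iota}(z_\iota-z_{\iota'})^{-1}.
\]
Lemma \ref{lA.3}, applied to each of the three progressions, shows $\prod_{\iota'\neq\iota}|z_\iota-z_{\iota'}|\geq d_n^2e^{-o(n)}$. Now use \eqref{2.6} with $N=3n$.
\end{proof}

Let $\cG$ be the group of isometries $g\xi=\pm\xi+l\al$ of $\bbT$, and write $|g|=|l|$.

\begin{lemma}\label{l2.4}
$(i)$ There is $n_0$ such that for all $n\geq n_0$, $E\in\Sigma$, and $\xi,\xi'\in2\Theta(E)$, some $g\in\cG$ satisfies $|g|\leq8n$ and $\|\xi'-g\xi\|\leq\delta_n/4$.

$(ii)$ If $(E,x,u)$ is a triple with $x\in\cD_\kappa$, then $|u(p)|\leq C_\kappa e^{-\ga|p|/5}$, $p\in\bbZ$.

$(iii)$ In the situation of $(ii)$, any triple $(E,x',u')$ has $x'=\pm(x+j\al)$ for some sign and some $j\in\bbZ$, and $u'$ is a multiple of $u(j\pm\cdot)$.
\end{lemma}
\begin{proof}
$(i)$ Let $x,x'\in\Theta(E)$, and apply Lemma \ref{l2.3} to $(x,-x,x')$ and to $(x',-x',x)$. For large $n$, both applications give $d_n\leq e^{-\ga n/3}$. Thus either
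\begin{equation}\label{2.7}
\|x'\pm x+l\al\|\leq e^{-\ga n/3}\ \text{ for some sign and some }|l|\leq4n,
\end{equation}
or both $2x$ and $2x'$ lie within $e^{-\ga n/3}$ of $\{l\al\,|\,|l|\leq4n\}$. Each alternative implies $(i)$.

$(ii)$ Use the phases $(x,-x,x+p\al)$ and $n=\lfloor(|p|-1)/4\rfloor$. For large $|p|$ we have $d_n\geq c_\kappa e^{-9\ve n}$, and hence $|u(p)|\leq Ce^{-0.9\ga n}$.

$(iii)$ Since $x\in\cD_\kappa$, \eqref{2.7} holds for all large $n$. Comparing consecutive $n$ and using \eqref{1.2} and \eqref{2.4}, one sees that the sign and $l$ are eventually constant. This identifies $x'$. The Wronskian of a bounded and a decaying solution vanishes, which identifies $u'$.
\end{proof}

Part $(i)$ is our substitute for a continuous rotation number. To exploit it, fix a large power of two $n_1\geq n_0$, and let $m$ run through $n_1,2n_1,4n_1,\dots$. We say that $\eta'\in\bbT$ is {\it linked} to $\eta\in\bbT$ if there are $g_m\in\cG$ with
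\begin{equation}\label{2.8}
g_{n_1}=\mathrm{id},\qquad|g_m|\leq24m,\qquad\|\eta'-g_m\eta\|\leq\delta_m.
\end{equation}
In this case $g_m^{-1}g_{2m}$ has length at most $72m$ and moves $\eta$ by at most $2\delta_m$. By \eqref{1.2} it is not a nontrivial translation. Therefore,
\begin{equation}\label{2.9}
g_{2m}\neq g_m\ \text{ implies }\ \|2\eta+l\al\|\leq2\delta_m\ \text{ for some }|l|\leq72m.
\end{equation}

\begin{theorem}\label{t2.5}
Assume Hypothesis \ref{h2.2}, and let $K$ be a component of $\Sigma$ with more than one point. Then the compact set $\Theta(K)=\bigcup_{E\in K}\Theta(E)$ has positive Lebesgue measure.
\end{theorem}
\begin{proof}
Suppose $\Theta(K)$ is a null set. We will show that the phases are then nearly constant along a subcontinuum, and that this contradicts potential theory.

Pick $E_1\in K\cap\partial\Sigma$ and $\xi_1\in2\Theta(E_1)$. There are arbitrarily small continua $K_1$ with $E_1\in K_1\subset K$ (see \cite[Ch.\ V]{Nad92}). For $E\in K_1$ put
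\[
\Xi(E)=\{g\xi\,|\,\xi\in2\Theta(E),\;|g|\leq8n_1,\;\|g\xi-\xi_1\|\leq\delta_{n_1}/2\}.
\]
The map $\Xi$ has a closed graph. If $K_1$ is small enough, then $2\Theta(E)$ lies within $\delta_{n_1}/4$ of $2\Theta(E_1)$, so $\Xi(E)\neq\emptyset$ by Lemma \ref{l2.4}\,$(i)$. By the same lemma, any two points of $\Xi(E)$ are linked.

Let $n$ be a large power of two. There are integers $b_-\in[-300n,0]$ and $b_+\in[0,300n]$ such that
\begin{equation}\label{2.10}
\|2\xi_1+(2b_\pm+l)\al\|>4\delta_m^{1/2},\quad|l|\leq200m,\;n_1\leq m<n.
\end{equation}
Indeed, by \eqref{1.2} the integers $l'$ with $\|2\xi_1+l'\al\|\leq4\delta_m^{1/2}$ are $e^{cm}$-separated. Since $m$ is dyadic and $n_1$ is large, the number of excluded values of $b_+$, or of $b_-$, is at most $\sum_{m<n}201m(1+1000ne^{-cm})<300n$.

Next, choose a closed arc $I\ni\xi_1$ of length at most $\delta_n^{1/2}$ whose endpoints $\chi_\pm$ lie outside the null set $\cG(2\Theta(K))$ and satisfy
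\begin{equation}\label{2.11}
\|2\chi_\pm+l\al\|>4\delta_m,\quad|l|\leq700m,\;m\geq n.
\end{equation}
This is possible because \eqref{2.11} excludes a set of measure $O(n\delta_n)$. Define
\[
W=\{\pm(\chi+p\al)\,|\,\chi\in I,\;b_-\leq p\leq b_+\}.
\]

We claim that if $\eta=\pm(\chi+p\al)\in W$ and $\eta'$ is linked to $\eta$, then $\eta'\in W$. We can write $g_n\eta=\pm(\chi+p'\al)$, possibly with the other sign, where $|p'-p|=|g_n|$. Suppose $p'\notin[b_-,b_+]$, and let $m<n$ be the last scale with $g_{2m}\neq g_m$. Then $|p'-p|\leq48m$, so one of $b_\pm$ is within $48m$ of $p$. Together with \eqref{2.9}, this contradicts \eqref{2.10}. Hence $p'\in[b_-,b_+]$.

Now write $\eta'=\pm(\chi'+p'\al)$ with the same sign as in $g_n\eta$, and suppose $\chi'\notin I$. Then $\eta'\neq g_n\eta$, so there is a first scale $m\geq n$ with $g_{2m}\neq g_m$. By \eqref{2.8}, $\|\chi'-\chi\|\leq\delta_m$, so an endpoint of $I$ is within $\delta_m$ of $\chi$. By \eqref{2.9}, $\|2\chi+l\al\|\leq2\delta_m$ for some $|l|\leq72m+600n$. This contradicts \eqref{2.11} and proves the claim.

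The set of $E\in K_1$ for which $\Xi(E)$ meets $W$ is closed and contains $E_1$. By the claim and the choice of $\chi_\pm$, it is also the set of $E$ for which $\Xi(E)$ lies in the interior of $W$. So it is open in $K_1$, and therefore equals $K_1$.

Let $y_1,\dots,y_4\in\bbT$ be the solutions of $2y\in\{\xi_1,\xi_1+\al\}$. We have shown that for each $E\in K_1$ there are $x\in\Theta(E)$ and $|j|\leq151n$ such that $x+j\al$ is within $\delta_n^{1/2}$ of some $y_s$. Put $N=152n$ and
\[
Q_n(E)=\prod_{s=1}^4P_{[-N,N]}(E,y_s),\qquad f_n=\frac{\ln|Q_n|}{\deg Q_n}.
\]
By \eqref{2.5}, \eqref{2.6}, and Bernstein's inequality in $x$, we have $f_n\leq o(1)$ on $\Sigma$ and $f_n\leq-c$ on $K_1$, with $c>0$ independent of $n$.

We now use the Bernstein--Walsh inequality twice (cf.\ \cite{Ra95}). For $\Sigma$ it gives $f_n-L\leq o(1)$ in $\Omega$. For $K_1$, whose Green's function is continuous, it gives $f_n\leq-c/2$ on a fixed neighborhood of $K_1$. This neighborhood contains a closed disk in $\Omega$ because $E_1\in\partial\Sigma$. The function $f_n-L$ is subharmonic in the connected set $\Omega\cup\{\infty\}$, so the two-constants theorem makes it negative at infinity for large $n$. But it vanishes there, since $Q_n$ is monic.
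\end{proof}

\section{An Exact Formula for the Eigenfunctions of $J$}\label{s3}

In this section we compute the overlap of an eigenfunction with its mirror image at a resonance, including the argument of this complex number. Introduce
\begin{equation}\label{3.1}
\Pi_n(x)=\prod_{j=1}^n[v(x)-v(x+j\al)]=\prod_{j=1}^n4\sin(\pi j\al)\sin(\pi(2x+j\al)),\quad\Pi_0=1.
\end{equation}
By Lemma \ref{lA.3} and $|\sin z|\geq|\sin(\Re z)|$,
\begin{equation}\label{3.2}
|\Pi_n(x)|\geq e^{-o(n)}\min_{1\leq j\leq n}\dist(2x+j\al,\bbZ),\quad x\in\bbC,
\end{equation}
uniformly in $x$. For real $x$ the two sides agree up to a factor $e^{o(n)}$.

Let $x\in\cD_\kappa$, and let $u$ be a bounded solution of $J(x)u=Eu$. We define
\begin{equation}\label{3.3}
T_\pm=T_\pm(x,u)=\sum_{j=0}^\infty\frac{\la^ju(\pm j)}{\Pi_j(\pm x)}.
\end{equation}
(The numbers $\la^j/\Pi_j(x)$ are the Fourier coefficients of the Floquet solutions of Sarnak's model \cite{Sa82}.) Furthermore, let
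\begin{align}
q_j(y;x)&=\frac{\sin(\pi(y+x))\sin(\pi(2x+j\al))}{\sin(2\pi x)\sin(\pi(y+x+j\al))},\qquad q_0=1,\notag\\
\varphi_\pm(y)&=\sum_{j=0}^\infty\frac{\la^ju(\pm j)}{\Pi_j(\pm x)}\,q_j(y;\pm x),\qquad
\Phi=T_+\varphi_-+T_-\varphi_+-T_+T_-.\label{3.4}
\end{align}
The coefficients in these series are $O(e^{-(\ga-2\ve)j})$. Thus they converge at the points $y=\pm x+n\al$, $n\geq0$.

\begin{theorem}\label{t3.1}
Assume Hypothesis \ref{h2.2}, let $x\in\cD_\kappa$, and let $u$ be a bounded solution of $J(x)u=Eu$. Then
\begin{equation}\label{3.5}
T_\pm\,u(\pm n)=\frac{\la^n\,\Phi(\pm x+n\al)}{\Pi_n(\pm x)},\quad n\geq0.
\end{equation}
\end{theorem}
\begin{proof}
The substitution $(x,u)\mapsto(-x,u(-\,\cdot))$ interchanges the two signs and preserves $\Phi$. For $j\geq1$ we have $q_j(x;x)=1$ and $q_j(-x;x)=0$. Hence $\Phi(\pm x)=T_\pm u(0)$, which is the case $n=0$. Consider the difference expression
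\[
(\cL f)(y)=[E-v(y)]f(y)-[v(x)-v(y)]f(y-\al)-\frac{\la^2f(y+\al)}{v(x)-v(y+\al)}.
\]
We first compute the residues of $\cL\Phi$ term by term. The residue of $\Phi$ at $x-j\al$, $j\geq1$, is
\[
\varrho_j=-\frac{T_+\la^ju(-j)}{v'(x)\Pi_{j-1}(-x)}.
\]
It follows that the residue of $\cL\Phi$ at $x-j\al$ is
\[
-\frac{T_+\la^j}{v'(x)\Pi_{j-1}(-x)}\big([E-v(x-j\al)]u(-j)-\la u(-j-1)-\la u(-j+1)\big)=0.
\]
For $j=1$, the last term comes from the zero of $v(x)-v(y+\al)$ and from $\Phi(x)=T_+u(0)$. The pole of $\Phi(y-\al)$ at $y=x$ is canceled by the factor $v(x)-v(y)$. The same statements hold at the points $-x-j\al$ and $-x$.

Let $\Phi_N$ be obtained by truncating the series $\varphi_\pm$ at $j=N$. Then $\cL\Phi_N$ is a rational function of $e^{2\pi iy}$. It is bounded as $\Im y\to\pm\infty$, because there $\Phi_N$ equals a constant plus $O(e^{-2\pi|\Im y|})$. By the computation above, its only poles are simple poles at $\pm x-j\al$ with $j\in\{1,N,N+1\}$, and their residues are $O(e^{-\ga N/2})$. Expanding in partial fractions and letting $N\to\infty$, we conclude that $\cL\Phi$ takes one and the same value $d$ at all points $\pm x+n\al$, $n\geq0$. Here the value of $[v(x)-v(y)]\Phi(y-\al)$ at $y=x$ is $-v'(x)\varrho_1=\la T_+u(-1)$, and similarly at $y=-x$.

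Define $\tilde u(n)=\la^n\Phi(x+n\al)/\Pi_n(x)$ for $n\geq0$, and $\tilde u(n)=T_+u(n)$ for $n\leq0$. Then
\begin{equation}\label{3.6}
((E-J(x))\tilde u)(n)=d\,\la^n/\Pi_n(x),\quad n\geq0.
\end{equation}
Multiply by $u(n)$ and sum over $n\geq0$. The Wronskian of $u$ and $\tilde u$ vanishes at $-1$ and tends to zero at $+\infty$, so $dT_+=0$. By symmetry, $dT_-=0$. If $T_+=T_-=0$, then $\Phi=0$. So $d=0$ in all cases, and \eqref{3.6} gives $\tilde u=T_+u$.
\end{proof}

For exponentially decaying $u$ we write (without complex conjugation)
\begin{equation}\label{3.7}
\nu(u)=\sum_{n\in\bbZ}u(n)^2,\qquad\beta_k(u)=\sum_{n\in\bbZ}u(n)u(k-n).
\end{equation}

\begin{lemma}\label{l3.2}
Fix $\kappa,c_1>0$. Let $x\in\cD_\kappa$, $J(x)u=Eu$, $\|u\|_\infty\leq2$, and $|T_\pm|\geq c_1$. Then
\begin{equation}\label{3.8}
|u(n)|\leq Ce^{-(\ga-1.1\ve)|n|},\quad n\in\bbZ.
\end{equation}
If in addition $2x+k\al\equiv\Delta\pmod1$ with $c_1\leq\Delta e^{\ve k}\leq1/c_1$, then as $k\to\infty$,
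\begin{equation}\label{3.9}
\beta_k(u)=(2\nu(u)+o(1))\,r,\qquad r=\frac{\la^k}{\Pi_k(x)}\frac{T_-}{T_+},\qquad|r|=e^{-(\ga-\ve)k+o(k)}.
\end{equation}
The estimates are uniform in $(E,x,u)$.
\end{lemma}
\begin{proof}
Let $1\leq i\leq n$ and $j\geq1$. The larger of $\|2x+i\al\|$ and $\|2x+(n+j)\al\|$ is at least $c(n+j)^{-\tau}$, and the smaller is at least $ce^{-\ve(n+j)}$. Inserting this into \eqref{3.2}, \eqref{3.4}, and \eqref{3.5} gives $|u(n)|\leq e^{-(\ga-\ve)n+o(n)}$. By symmetry, \eqref{3.8} follows.

Under the additional assumption, $\|2x+l\al\|\geq ck^{-\tau}$ for $|l|\leq3k$, $l\neq k$. The estimate of $|r|$ follows from the remark after \eqref{3.2}. For $0\leq i\leq k/2$ we have $|\Pi_i(-x)|=e^{o(k)}$ and
\begin{align*}
\Pi_{k+i}(x)&=\Pi_k(x)\Pi_i(-x)\big(1+O(k^C\Delta)\big),\\
\Phi(x+(k+i)\al)&=\Phi(-x+i\al+\Delta)=\Phi(-x+i\al)+O(k^C\Delta).
\end{align*}
For the second line, note that the terms of \eqref{3.4} with $j\leq k$ have denominators at least $ck^{-\tau}$ between the two arguments. The terms with $j>k$ contribute $O(e^{-\ga k/2})$ at either argument.

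Put $Z(j)=u(k-j)-ru(j)$. Comparing the two signs in \eqref{3.5}, we get $|Z(j)|\leq|r|\Delta e^{o(k)}$ for $-k/2\leq j\leq0$. The sequence $u(k-\cdot)$ solves the equation with phase $x-\Delta$, so $(J(x-\Delta)-E)Z=O(|r|\Delta)$. The bound on the transfer matrices then yields
\[
|Z(j)|\leq|r|e^{\ga j-\ve k+o(k)},\quad0\leq j\leq k/2.
\]
With \eqref{3.8} this gives $\sum_{|j|\leq k/2}|u(j)Z(j)|\leq|r|e^{-0.45\ve k+o(k)}$. Also by \eqref{3.8}, $\sum_{j<-k/2}|u(j)u(k-j)|=o(|r|)$. Since the sum defining $\beta_k$ is symmetric about $k/2$, \eqref{3.9} follows.
\end{proof}

\section{Floquet Solutions and Resonances of $H$}\label{s4}

We now describe $\Sigma$ near an eigenvalue of $J(x)$. The passage from eigenfunctions of $J(x)$ to Floquet solutions of $H$ follows \cite{Pu04}, and the averaging argument goes back to Moser and P\"oschel \cite{MP84}.

Let $\cT_\kappa$ be the set of triples with $x\in\cD_\kappa$. By Lemma \ref{l2.4}\,$(ii)$ it is compact in $\bbC\times\bbT\times\ell^1(\bbZ)$. For periodic scalar or matrix functions we use the Banach algebra norms $|f|_s=\sum_n|\hat f(n)|e^{s|n|}$. Given $(E,x,u)\in\cT_\kappa$, put $\zeta=e^{2\pi ix}$, $\psi(\theta)=\sum_nu(n)e^{2\pi in\theta}$, and
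\[
B(\theta)=\begin{pmatrix}\psi(\theta)&\psi(-\theta)\\\zeta^{-1}\psi(\theta-\al)&\zeta\psi(\al-\theta)\end{pmatrix},\qquad D=\diag(\zeta,\zeta^{-1}).
\]
The equation $J(x)u=Eu$ is equivalent to $A_E(\theta)B(\theta)=B(\theta+\al)D$. Hence $\det B$ is constant, and equal to its mean value
\begin{equation}\label{4.1}
\omega=2i\sum_{n\in\bbZ}u(n)^2\sin(2\pi(x+n\al)).
\end{equation}
The columns of $B$ vanish nowhere, since $\al$ is irrational. If they were proportional, their ratio would be an eigenfunction of the rotation by $\al$ with eigenvalue $\zeta^{\pm2}$, which $x\in\cD_\kappa$ excludes. So $\omega\neq0$, and $|\omega|$ is bounded below on $\cT_\kappa$. A direct computation gives
\begin{align}
&B(\theta+\al)^{-1}A_{E+t}(\theta)B(\theta)=D(I+tF(\theta))=De^{tF(\theta)},\label{4.2}\\
&F(\theta)=\frac1\omega\begin{pmatrix}\psi(\theta)\psi(-\theta)&\psi(-\theta)^2\\-\psi(\theta)^2&-\psi(\theta)\psi(-\theta)\end{pmatrix}.\notag
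\end{align}
Three Fourier coefficients of $F$ will matter:
\begin{equation}\label{4.3}
a:=\hat F_{11}(0)=\nu(u)/\omega,\qquad\hat F_{12}(-k)=-\hat F_{21}(k)=\beta_k(u)/\omega.
\end{equation}
Since $u$ is complex-valued, $\nu(u)$ may vanish. In that case we call the triple {\it degenerate}.

\begin{lemma}\label{l4.1}
Let $(E,x,u),(E',x',u')\in\cT_\kappa$, and let $\rho=|E'-E|+|x'-x|$ be small. Then $\|u'-u\|_1\leq C_\kappa\rho$ and
\begin{equation}\label{4.4}
(E'-E)\sum_{n\in\bbZ}u(n)u'(n)=(x'-x)(2\pi i\omega+O(\rho)).
\end{equation}
Moreover, the phases of the degenerate triples in $\cT_\kappa$ form a null set.
\end{lemma}
\begin{proof}
Write the first column of $B'$ as $B(f,g)^\top$. By \eqref{4.2}, both $f(\cdot+\al)-f$ and $\zeta^2g(\cdot+\al)-g$ are $O(\rho)$ in the norm $|\cdot|_{\ga/6}$. Dividing the Fourier coefficients by the small divisors, which are at least $ce^{-\ve|n|}$, we get $|f-\hat f(0)|_0+|g|_0=O(\rho)$. Thus $u'=\hat f(0)u+O(\rho)$ in $\ell^1(\bbZ)$, and $u'(0)=u(0)=1$ gives the first assertion. Equation \eqref{4.4} follows from \eqref{4.1} and
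\[
(E'-E)\sum_nu(n)u'(n)=\sum_n[v(x'+n\al)-v(x+n\al)]u(n)u'(n).
\]
In particular, $\rho\leq C|E'-E|$. If both triples are degenerate, then $\sum uu'=-\frac12\sum(u-u')^2=O(\rho^2)$, so $|x'-x|\leq C|E'-E|^3$. Therefore the degenerate phases can be covered by $O(\delta^{-2})$ intervals of length $O(\delta^3)$ for every small $\delta$.
\end{proof}

We denote by $\Gamma^\pm_\delta(x)$ the triangles $\{y\in\bbC\,|\,|\Re y-x|<\pm\Im y<\delta\}$.

\begin{lemma}\label{l4.2}
Let $(E,x,u)\in\cT_\kappa$.

$(i)$ There are $C_0,t_0>0$, independent of the triple, such that
\begin{equation}\label{4.5}
E+t\in\Sigma\ \text{ and }\ |t|\leq t_0\ \text{ imply }\ |\Re(at)|\leq C_0|t|^2.
\end{equation}

$(ii)$ If the triple is nondegenerate, then for some $\delta>0$ there are $E(y)\in\Omega$ and $u_y\in\ell^1(\bbZ)$, holomorphic in $y\in\Gamma^\pm_\delta(x)$, with $J(y)u_y=E(y)u_y$, $u_y(0)=1$, and $\|u_y-u\|_1=O(|y-x|)$.
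\end{lemma}
\begin{proof}
Let $\sigma_3=\diag(1,-1)$. Solve $D^{-1}Y(\cdot+\al)D-Y=F-a\sigma_3$ by Fourier series, with $Y$ traceless and $|Y|_{\ga/7}\leq C_\kappa$. Conjugation by $e^{tY}$ turns \eqref{4.2} into $De^{at\sigma_3}+O(t^2)$ on a strip. Now $(i)$ follows from Lemma \ref{lA.2} and Theorem \ref{tA.1}\,$(i)$.

Let $a\neq0$, and let $t$ be small with $|\Re(at)|>|at|/3$. Then $E+t\in\Omega$. Lemma \ref{lA.2} provides an invariant section $(1,O(t))^\top$ with multiplier $\zeta e^{at+O(t^2)}$, holomorphic in $(\theta,t)$. By \eqref{1.2}, multiplying the section by a scalar function $1+O(t^2)$ makes the multiplier a constant $e^{2\pi iy(t)}$, where $y(t)=x+at/(2\pi i)+O(t^2)$. Undoing the conjugations and taking Fourier coefficients of the first component gives an eigenfunction $u+O(t)$ of $J(y(t))$ with eigenvalue $E+t$. By Rouch\'e's theorem, $y(t)$ has a holomorphic inverse on $\Gamma_\delta^\pm(x)$ for small $\delta$.
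\end{proof}

The next lemma makes \eqref{1.5} precise: a connected subset of $\Sigma$ cannot pass a resonance unless $\beta_k/\nu$ is nearly imaginary.

\begin{lemma}\label{l4.3}
Let $k$ run through an infinite subset of $\bbN$, and let $(E_k,x_k,u_k)\in\cT_\kappa$ converge to a nondegenerate triple $(E,x,u)$. Suppose that the $u_k$ satisfy \eqref{3.8} uniformly, that
\[
2x_k+k\al\equiv\Delta_k\in[e^{-\ve k},2e^{-\ve k}]\pmod1,\qquad|\beta_k(u_k)|=e^{-(\ga-\ve)k+o(k)},
\]
and that $h_k=\pi\Delta_k\beta_k(u_k)/\nu(u_k)$ satisfies $|\Re h_k|\geq c|h_k|$ for some $c>0$. Let $K\subset\Sigma$ be a connected set containing all $E_k$, with $\diam K\leq\min\{t_0,|a|/(10C_0)\}$. Then
\begin{equation}\label{4.6}
\Im(a(E'-E))\geq0,\quad E'\in K.
\end{equation}
\end{lemma}
\begin{proof}
Consider \eqref{4.2} for the $k$th triple and for $|a_kt|\leq4\Delta_k$, and put $s=\ga-1.2\ve$. Then $|F|_s\leq C$ and $|h_k|=e^{-\ga k+o(k)}$. We first remove the nonresonant Fourier modes, as in \cite{HY12}.

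On traceless matrix functions, let $P$ be the projection onto the modes $|n|\leq5k$, with three exceptions: the diagonal mode $0$, the mode $-k$ of the $(1,2)$ entry, and the mode $k$ of the $(2,1)$ entry. On the range of $P$, the map $\mathcal AY=D^{-1}Y(\cdot+\al)D-Y$ has an inverse of norm $O(k^\tau)$. Define $X$ by
\[
e^{-Y(\cdot+\al)}De^{tF}e^Y=De^X.
\]
Then $X=tF-\mathcal AY+Q(t,Y)$, where $Q$ is analytic and vanishes to second order at the origin. The contraction principle gives a solution of $Y=\mathcal A^{-1}P(tF+Q(t,Y))$, continuous in $t$, with $|Y|_s=O(k^\tau|t|)$. For this $Y$,
\[
PX=0,\qquad|X-t(I-P)F|_s=O(k^{2\tau}|t|^2).
\]
Both $k^{2\tau}\Delta_k^2e^{-sk}$ and $e^{-5sk}$ are $o(|h_k|)$. We conjugate once more, by $\diag(1,e^{2\pi ik\theta})$, and use \eqref{4.3}. Up to a constant factor of modulus one, the cocycle becomes
\begin{equation}\label{4.7}
\exp\begin{pmatrix}w(t)&a_kth_k/(\pi\Delta_k)\\-a_kth_k/(\pi\Delta_k)&-w(t)\end{pmatrix}+o(|h_k|),
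\end{equation}
uniformly for real $\theta$. Here
\begin{equation}\label{4.8}
w(t)=i\pi\Delta_k+\hat X_{11}(0)=i\pi\Delta_k+a_kt+o(\Delta_k).
\end{equation}
The factor $e^{i\pi\Delta_k\sigma_3}$ coming from $D$ has been absorbed into the exponential at the cost $O(\Delta_k|h_k|)$. Extend $w$ continuously to $\bbC$ so that the estimate in \eqref{4.8} holds everywhere.

We claim that $\Im w(t)\neq0$ whenever $E_k+t\in K$. Suppose otherwise. Then $\Im(a_kt)=-\pi\Delta_k(1+o(1))$, while $|\Re(a_kt)|\leq C_0|t|^2\leq|a_kt|/5$ by \eqref{4.5}. Hence $|a_kt|\leq4\Delta_k$, and a second use of \eqref{4.5} gives $a_kt=-i\pi\Delta_k(1+o(1))$. So \eqref{4.7} equals
\[
\exp\begin{pmatrix}w&-ih_k\\ih_k&-w\end{pmatrix}+o(|h_k|),\qquad w\in\bbR.
\]
The matrix in the exponent has eigenvalues $\pm(w^2+h_k^2)^{1/2}$. On the compact set of $(w,h)\in\bbR\times\bbC$ with $|w|+|h|=1$ and $|\Re h|\geq c|h|$, one has $w^2+h^2\notin(-\infty,0]$. By homogeneity, the real parts of the eigenvalues have modulus at least $c'(|w|+|h_k|)$, and the matrix can be diagonalized with bounded condition number. For large $k$, Lemma \ref{lA.2} now gives $E_k+t\notin\Sigma$. This contradiction proves the claim.

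Since $w(0)=i\pi\Delta_k$ and $K$ is connected, $\Im w(E'-E_k)>0$ for all $E'\in K$. Letting $k\to\infty$ in \eqref{4.8} yields \eqref{4.6}.
\end{proof}

\section{Spectra of Almost Mathieu Operators with Complex Coupling Constants}\label{s5}

In this section we continue $T_-/T_+$ through the resolvent set and prove Theorem \ref{t1.1}. The continuation may move the center of the eigenfunction, so we allow for translations. Given a family of eigenfunctions $u_x$ of $J(x)$, put
\begin{equation}\label{5.1}
T_{m,\pm}(x)=T_\pm(x+m\al,u_x(\cdot+m)),\qquad\Lambda_m(x)=\frac{T_{m,-}(x)}{T_{m,+}(x)},\quad m\in\bbZ.
\end{equation}

\begin{lemma}\label{l5.1}
Let $\cX\subset\cD_\kappa$ have positive measure, and let a nondegenerate triple $(E(x),x,u_x)$ be given for each $x\in\cX$. Then there are a set $\cX'\subset\cX$ of positive outer measure, $\delta>0$, integers $m_\pm$, and meromorphic functions $f_\pm$ on the connected set $\bigcup_{x\in\cX'}\Gamma^+_\delta(x)$ with the following properties.

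$(i)$ For $x\in\cX'$ and $m\in\{m_+,m_-\}$, both $T_{m,+}(x)$ and $T_{m,-}(x)$ are nonzero.

$(ii)$ As $y\to x\in\cX'$ within $\Gamma^+_\delta(x)$, $f_+(y)\to\Lambda_{m_+}(x)$ and $f_-(y)\to\overline{\Lambda_{m_-}(x)}$.

$(iii)$ Both $f_+$ and $f_-$ continue meromorphically along a common vertical ray, and tend to $1$ along it as $\Im y\to+\infty$.
\end{lemma}
\begin{proof}
For $E\in\Omega$, consider continuous solutions $\Psi\neq0$ of
\begin{equation}\label{5.2}
A_E(\theta)\Psi(\theta)=e^{2\pi iy}\Psi(\theta+\al).
\end{equation}
The stable and unstable bundles have nonvanishing analytic sections, locally holomorphic in $E$. The winding numbers of their multipliers are locally constant in $E$ and vanish for large $E$. Since $\Omega$ is connected, they vanish throughout $\Omega$. By \eqref{1.2} the sections can therefore be rescaled to analytic solutions of \eqref{5.2}, with $2\pi\Im y=\pm L(E)$ and with $y$ and $\Psi$ locally holomorphic in $E$. Every other solution is a constant multiple of $e^{2\pi im\theta}$ times one of these two, and has exponent $y-m\al$.

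The Fourier coefficients $u$ of the first component of $\Psi$ satisfy $J(y)u=Eu$. Conversely, every $\ell^1$ eigenfunction of $J(y)$ with eigenvalue $E$ arises in this way. As $E\to\infty$, the multipliers of the sections with first component $1$ are $E^{\mp1}(1+O(1/E))$ on any fixed strip. So each branch of $u$ near infinity has a center $m\in\bbZ$, in the sense that
\begin{equation}\label{5.3}
\sum_{n\neq m}|u(n)|=O(|u(m)/E|).
\end{equation}

For each $x\in\cX$ take the functions from Lemma \ref{l4.2}\,$(ii)$ with rational $\delta$, and pick a point $y_*\in\Gamma^+_\delta(x)$ with rational coordinates. A given exponent belongs to only countably many $E\in\Omega$, and the germ of $(E(y),u_y)$ at $y_*$ is determined by $E(y_*)$. Hence there is a set $\cX'$ of positive outer measure on which $\delta$, $y_*$, and the germs at $y_*$ and $\overline{y_*}$ do not depend on $x$. Since triangles are convex, the functions glue to holomorphic functions on the unions $\bigcup_{x\in\cX'}\Gamma^\pm_\delta(x)$.

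For either bundle, $y'=dy/dE$ is a single-valued holomorphic function on $\Omega$ that does not vanish identically. Continuing $E(y)$ vertically away from the real axis amounts to solving $\dot E=\pm i/y'(E)$. Because $L(E)=2\pi|\Im y|$, the solution stays in a compact subset of $\Omega$ for finite times. It can therefore stop only by converging to a zero of $y'$, which is possible for only countably many values of $\Re y$. Choose a vertical ray starting in the upper union such that it and its complex conjugate avoid these values. Along both rays $E\to\infty$. Let $m_+$ and $m_-$ be the centers \eqref{5.3} on the upper and the lower ray, respectively.

By \eqref{3.2}, formula \eqref{5.1} defines functions $T_{m,\pm}(y)$ that are holomorphic on the unions of triangles and meromorphic along the rays. For $y\in\Gamma^\pm_\delta(x)$ one has $\dist(2y+j\al,\bbZ)\geq c\|2x+j\al\|$. Dominated convergence gives $T_{m,\pm}(y)\to T_{m,\pm}(x)$ as $y\to x$ in either triangle. By \eqref{3.1} and \eqref{5.3}, $T_{m_+,\pm}(y)/u_y(m_+)\to1$ along the upper ray, and $T_{m_-,\pm}(y)/u_y(m_-)\to1$ along the lower ray. So these functions do not vanish identically, and by Theorem \ref{tA.4}, $(i)$ holds after deleting a null set from $\cX'$. Finally, set $f_+(y)=\Lambda_{m_+}(y)$ and $f_-(y)=\overline{\Lambda_{m_-}(\bar y)}$.
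\end{proof}

\begin{theorem}\label{t5.2}
Assume Hypothesis \ref{h2.2}. Then $\Sigma$ is totally disconnected.
\end{theorem}
\begin{proof}
Suppose $K$ is a component of $\Sigma$ with more than one point.

{\it Step 1. An interval of phases.} By Lemma \ref{l4.1}, almost every $x$ has the following property: each $x+j\al$ is a density point of some $\cD_\kappa$ and is not the phase of a degenerate triple. By Theorem \ref{t2.5} there is a triple $(E_0,x_0,u_0)$ with such a phase and with $E_0\in K$. After a translation and rescaling of $u_0$ we may assume $\|u_0\|_\infty=1$. Fix $\kappa\in(0,1)$ such that $x_0$ is a density point of $\cD_{2\kappa}$. Let $I_0=[x_0-\rho,x_0+\rho]$ with $\rho>0$ small.

The set $\Theta(E)$ meets $I_0$ for all $E\in\Sigma$ near $E_0$. Indeed, consider triples with $\|u\|_\infty=1$ whose energies tend to $E_0$. By Lemma \ref{l2.4}\,$(iii)$, after passing to a subsequence and applying a fixed translation or reflection, the phases tend to $x_0$ and the solutions tend pointwise to a unimodular multiple of $u_0$. Dividing by the value at $0$ then gives triples with phases in $I_0$. So we can choose a continuum $K_0$ with $E_0\in K_0\subset K$ and $\diam K_0\leq\rho$, such that $\Theta(E)\cap I_0\neq\emptyset$ for all $E\in K_0$.

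Next, no set $\Theta(E)\cap I_0$ contains points $x<y<x'$ on both sides of some $y\in\cD_\kappa$. To see this, choose $n_1$ so large that $4\delta_m<\kappa e^{-36\ve m}$ for $m\geq n_1$, and let $4\rho\leq\delta_{n_1}$. Then $2x'$ is linked to $2x$. At the first scale $m$ with $g_{2m}\neq g_m$ we have $2(x'-x)\leq\delta_m$, and \eqref{2.9} gives $\|4y+l\al\|\leq4\delta_m$ for some $|l|\leq72m$. This contradicts \eqref{2.4}.

It follows that every $y\in\cD_\kappa$ between two points of $\Theta(K_0)\cap I_0$ belongs to $\Theta(K_0)$. Otherwise the energies with phases in $I_0$ to the left and to the right of $y$ would split $K_0$ into two disjoint nonempty closed sets.

By Lemma \ref{l4.1}, for small $\rho$ all triples in $\cT_\kappa$ with $E\in K_0$ and $x\in I_0$ have $u$ close to $u_0$. They are therefore nondegenerate, and by \eqref{4.4} they are determined by their phases. We denote them by $(E(x),x,u_x)$. They depend continuously on $x$, and
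\begin{equation}\label{5.4}
a(x)(E(x')-E(x))=2\pi i(x'-x)(1+o(1))\ \text{ as }x'\to x.
\end{equation}
We also take $\rho$ so small that $K_0$ satisfies the diameter condition of Lemma \ref{l4.3} for all these triples. Since $K_0\neq\{E_0\}$, we have $\Theta(K_0)\cap I_0\neq\{x_0\}$. Thus there is an open interval $I\subset I_0$ with endpoint $x_0$ such that $E(x)\in K_0$ is defined for all $x\in I\cap\cD_\kappa$.

Let $\cX$ be the set of density points $x\in I$ of $\cD_{2\kappa}$ with $\inf_l(1+|l|)^2\|4x+l\al\|>0$. It has positive measure. Let $\cX'$, $m_\pm$, and $f_\pm$ be given by Lemma \ref{l5.1}. Let $\cX''\supset\cX'$ be the measurable set of $x\in\cX$ at which the four numbers in Lemma \ref{l5.1}\,$(i)$ are nonzero.

{\it Step 2. The resonances are crosses.} Fix $x\in\cX''$, and let $k\to+\infty$ along any sequence with
\begin{equation}\label{5.5}
\|2x+k\al\|=O(1/k).
\end{equation}
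Such sequences exist by \cite[Theorem 440]{HW79}. For $\Delta_k\in[e^{-\ve k},2e^{-\ve k}]$, let $x_k=x+O(1/k)$ solve $2x_k+k\al\equiv\Delta_k\pmod1$. For large $k$ we can choose $\Delta_k$ so that $x_k\in\cD_\kappa$. Indeed,
\[
\|4x_k+l\al\|=\|2\Delta_k+(l-2k)\al\|.
\]
This is at least $\frac12\|4x+l\al\|$ for $|l|\leq(\ln k)^2$. It equals $2\Delta_k$ for $l=2k$, and it is at least $ck^{-\tau}$ for the other $|l|\leq10k$. Thus the conditions in \eqref{2.4} hold for $|l|\leq10k$. Those with $|l|>10k$ exclude a set of $\Delta_k$ of measure $O(e^{-5\ve k})$.

Write $u_k=u_{x_k}$ and let $m\in\{m_+,m_-\}$. The functions $T_{m,\pm}$ are continuous on $I\cap\cD_\kappa$. So Lemma \ref{l3.2} applies to the phase $x_k+m\al$, the solution $u_k(\cdot+m)$, and the index $k-2m$. Since $\beta_{k-2m}(u_k(\cdot+m))=\beta_k(u_k)$, it gives
\begin{equation}\label{5.6}
\frac{\beta_k(u_k)}{2\nu(u_k)}=(1+o(1))\,\frac{\la^{k-2m}\Lambda_m(x)}{\Pi_{k-2m}(x_k+m\al)},\quad m\in\{m_+,m_-\}.
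\end{equation}
It also verifies all hypotheses of Lemma \ref{l4.3} except $|\Re h_k|\geq c|h_k|$.

The conclusion \eqref{4.6} is false for $K_0$. This follows from \eqref{5.4}, since $I\cap\cD_\kappa$ contains points $x'<x$ arbitrarily close to $x$. Hence no subsequence satisfies $|\Re h_k|\geq c|h_k|$, which means that $h_k/\overline{h_k}\to-1$. The denominator in \eqref{5.6} is real, so
\begin{equation}\label{5.7}
\mu^kG(x)\to-1,\qquad\mu=\la/\bar\la,\quad G(x)=\mu^{-2m_+}\Lambda_{m_+}(x)\big/\,\overline{\Lambda_{m_+}(x)}.
\end{equation}

{\it Step 3. Two identities.} Suppose $x,x'\in\cX''$ and $2x'\equiv2x+j\al\pmod1$. If the sequence $k$ satisfies \eqref{5.5} for $x$, then $k-j$ satisfies it for $x'$. So $G(x')=\mu^jG(x)$ by \eqref{5.7}. As a function of $2x$, $G$ therefore extends to a measurable unimodular eigenfunction of the rotation by $\al$, with eigenvalue $\mu$. Such a function is a constant multiple of a character, and by \eqref{5.7} the constant is $-1$. Thus, for some $p\in\bbZ$,
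\begin{equation}\label{5.8}
\mu=e^{2\pi ip\al},\qquad G(x)=-e^{4\pi ipx}\ \text{ for a.e.\ }x\in\cX''.
\end{equation}

Next we compare the two values of $m$ in \eqref{5.6}. By \eqref{3.1}, if $y_k\to y$ and $\|2y_k+k\al\|\to0$, then
\[
\frac{\Pi_k(y_k)}{\Pi_{k-2}(y_k+\al)}\to R_0(y):=16\sin(2\pi y)\sin^2(\pi(2y+\al))\sin(\pi(2y+2\al)).
\]
Consequently,
\begin{equation}\label{5.9}
\Lambda_{m_-}(x)=\la^{2(m_--m_+)}R(x)\Lambda_{m_+}(x),\quad x\in\cX'',
\end{equation}
where $R(x)$ is a fixed product of $|m_+-m_-|$ factors of the form $R_0(x+j\al)^{\pm1}$.

{\it Step 4. Continuation to infinity.} By \eqref{5.8}, \eqref{5.9}, Lemma \ref{l5.1}\,$(ii)$, and Theorem \ref{tA.4},
\begin{equation}\label{5.10}
\frac{f_+(y)}{f_-(y)}=-\bar\la^{\,2(m_+-m_-)}\mu^{2m_+}\frac{e^{4\pi ipy}}{R(y)}
\end{equation}
on the union of the upper triangles, and hence along the ray of Lemma \ref{l5.1}\,$(iii)$. Along the ray the left-hand side tends to $1$. Since $|R_0(y)|=e^{8\pi\Im y}(1+o(1))$, the right-hand side has modulus
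\[
|\la|^{2(m_+-m_-)}e^{4\pi q\Im y}(1+o(1))
\]
for some integer $q$. Hence $q=0$, and then $m_+=m_-$ because $|\la|\neq1$. So $R=1$, which forces $p=0$, and $\mu=1$ by \eqref{5.8}. The right-hand side of \eqref{5.10} is then identically $-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}]
Item $(i)$ follows from Theorem \ref{t5.2} and Lemma \ref{l2.1}.

For $(ii)$, write $b(n)=\la v(\theta'+iy+n\al)$ with real $\theta'$ and $y$. Then $M=|\la|e^{2\pi|y|}$, and $y=0$ precisely when $|c_+|=|c_-|$. Let $y\neq0$. By Theorem \ref{tA.1}, $E$ is in the resolvent set if and only if $L(E,\cdot)$ is positive and affine near $y$. By \eqref{2.2} this means $L(E)>0$ if $M\leq1$, and $L(E)\neq\ln M$ if $M>1$. In the first case the spectrum is $\Sigma_\la$. In the second case $\ln M>\ell$, so the spectrum is a compact level set of the harmonic function $L$ on $\Omega$, and consists of finitely many analytic arcs. This argument applies to every irrational $\al$.

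For $(iii)$, note that the set of $(\al,\la,E)\in\bbT\times\bbC^2$ for which the cocycle \eqref{1.3} is not uniformly hyperbolic is closed. Fix $j\in\bbN$ and a compact set of couplings with $|\la|\neq0,1$. Consider the frequencies $\al$ for which some slice of this closed set, with $\la$ in the compact set, contains a continuum of diameter at least $1/j$. They form a closed set, because Hausdorff limits of compact connected sets are connected. Taking a countable union, we see that the irrational $\al$ for which $(i)$ holds for all admissible $\la$ form a $G_\delta$ set. Its complement consists of rational and Liouville numbers, and so has Hausdorff dimension zero.
\end{proof}

\appendix
\section{Cocycles, Products of Sines, and Boundary Values}\label{sA}

This appendix collects the known results used above. For continuous $A\colon\bbT\to SL(2,\bbC)$, write $A_n(\theta)=A(\theta+(n-1)\al)\cdots A(\theta)$. The cocycle $A$ is {\it uniformly hyperbolic} if $\bbC^2$ splits into two continuous invariant line bundles, one exponentially contracted and the other exponentially expanded. This is an open condition on $(\al,A)$.

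\begin{theorem}\label{tA.1}
Let $\al$ be irrational.

$(i)$ {\rm(\cite{Jo86}, \cite{SS74})} Let $V\colon\bbT\to\bbC$ be continuous. Then $E$ belongs to the spectrum of $S^++S^-+V(\theta+\cdot\,\al)$ if and only if $\left(\begin{smallmatrix}E-V&-1\\1&0\end{smallmatrix}\right)$ is not uniformly hyperbolic. This holds if and only if the eigenvalue equation has a nonzero bounded solution for some $\theta$.

$(ii)$ {\rm(\cite{Av15})} Let $A$ be analytic. The Lyapunov exponent of $A(\cdot+iy)$ is a convex, piecewise affine function of $y$ with slopes in $2\pi\bbZ$. The cocycle $A$ is uniformly hyperbolic if and only if this function is positive and affine near $y=0$. In that case the invariant bundles are analytic in $\theta$ and holomorphic in holomorphic parameters, and the Lyapunov exponent is harmonic in such parameters.

$(iii)$ {\rm(\cite{Fu97})} If $A$ has Lyapunov exponent $L$, then $\sup_\theta\|A_n(\theta)\|\leq e^{Ln+o(n)}$.
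\end{theorem}

Item $(i)$ does not require $V$ to be real. Its second equivalence is the Sacker--Sell criterion. For the first, uniform hyperbolicity gives an exponentially decaying Green's function, and truncations of a bounded solution form a Weyl sequence. By subadditivity and Dini's argument, $(iii)$ is uniform on compact families on which $L$ is continuous.

\begin{lemma}\label{lA.2}
There are absolute constants $c,C>0$ with the following property. Let $A=\diag(e^w,e^{-w})+A'$ be an $SL(2,\bbC)$ cocycle with $0<|\Re w|\leq1$ and $\sup\|A'\|\leq c|\Re w|$. Then $A$ is uniformly hyperbolic, and one invariant bundle is spanned by $(1,f)^\top$ with $|f|\leq C\sup\|A'\|/|\Re w|$. If the hypotheses hold on a strip and $A$ is holomorphic in $\theta$ and in parameters, then so is $f$.
\end{lemma}

This is the usual cone criterion. The graph transform of $A$, or of its inverse, is a contraction on $\{f\,|\,\sup|f|\leq1\}$ with constant at most $1-c'|\Re w|$. The same argument applies near the other coordinate axis.

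\begin{lemma}\label{lA.3}
Assume \eqref{1.2}. Let $I$ be an interval of at most $n$ integers, let $y\in\bbR$, and let $j_0\in I$ minimize $\|y+j\al\|$. Then, uniformly in $y$ and $I$,
\[
\sum_{j\in I\backslash\{j_0\}}\ln|2\sin(\pi(y+j\al))|=o(n).
\]
\end{lemma}
\begin{proof}
For $j\neq j_0$ we have $\|y+j\al\|\geq cn^{-\tau}/2$. So we may truncate $\ln|2\sin(\pi\,\cdot)|$ from below at the level $\ln(cn^{-\tau})$. The truncated function has variation $O(\ln n)$ and integral $o(1)$. By \eqref{1.2}, the unnormalized discrepancy of the points $y+j\al$, $j\in I$, is $O(n^{1-\sigma})$ for some $\sigma>0$. Koksma's inequality completes the proof (see \cite[Ch.\ 2]{KN74}).
\end{proof}

\begin{theorem}[{Luzin--Privalov, cf.\ \cite[Ch.\ III]{Ko98}}]\label{tA.4}
Let $\cX\subset\bbR$ have positive outer measure, and suppose $U=\bigcup_{x\in\cX}\Gamma^+_\delta(x)$ is connected. If $f$ is meromorphic in $U$ and $f(y)\to0$ as $y\to x$ within $\Gamma^+_\delta(x)$ for every $x\in\cX$, then $f=0$. The same holds for the lower triangles.
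\end{theorem}

No measurability of $\cX$ is needed. After shrinking $\delta$ and $\cX$, the function $f$ is bounded and $U$ is a Lipschitz Jordan domain. The nontangential limits of $f$ then vanish on a measurable set containing almost all of $\cX$, and the theorem of F.\ and M.\ Riesz applies.

\end{document}
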